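\documentclass[oneside,reqno,11pt]{amsart}

\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\begin{document}

\title[Subgroups of Poincar\'e duality groups]{Finitely generated subgroups of three-dimensional Poincar\'e duality groups}
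\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a three-dimensional Poincar\'e duality group with a nontrivial finitely generated normal subgroup of infinite index is the fundamental group of a closed $3$-manifold. Nothing is assumed about the relations of the subgroup or about the quotient. The result follows from a case of the coherence problem for these groups: every finitely generated commensurated subgroup is of type $\FP$.

We also show that every subgroup $H$ of such a group satisfies $b_2^{(2)}(H)\leq b_1^{(2)}(H)$. We deduce that a finitely generated subgroup is of type $\FP$ if it is linear, left-orderable, or satisfies the weak Atiyah conjecture. Hence three-dimensional Poincar\'e duality groups in these classes are almost coherent. We do not prove almost coherence in general, but show that it is equivalent to the Atiyah conjecture for the subgroups of infinite index.
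\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Poincar\'e duality groups are the algebraic counterparts of closed aspherical manifolds. In dimension two they are exactly the fundamental groups of closed aspherical surfaces, by work of Eckmann, M\"uller and Linnell~\cite{Eck87}. Whether the analogous statement holds in dimension three is a long-standing problem of Wall; see~\cite{Wal04,Hil20}.

\begin{defn}\label{def:pd}
A group $G$ is of type $\FP$ if the trivial module $\Z$ has a resolution of finite length by finitely generated projective $\Z G$-modules. It is a \emph{$\PD_3$-group} if, in addition,
\[
H^3(G;\Z G)\cong\Z,\qquad H^k(G;\Z G)=0\quad\text{for }k\neq3.
\]
A $\PD_3$-group is \emph{orientable} if it acts trivially on $H^3(G;\Z G)$.
\end{defn}

Much of the subgroup theory of $3$-manifold groups rests on the theorem of Scott and Shalen that their finitely generated subgroups are finitely presented~\cite{Sco73}. For $\PD_3$-groups, even the homological form of this theorem is an open question. A group is \emph{almost coherent} if all its finitely generated subgroups are of type $\FP_2$, and the question is whether every $\PD_3$-group is almost coherent; see~\cite{Hil20}. The surface subgroup theorem of Kapovich--Kleiner~\cite{KK05} and the Tits alternative of Boileau--Boyer~\cite{BB19} both carry a hypothesis of this kind.

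The question already arises for normal subgroups. Hempel and Jaco~\cite{HJ72} described the $3$-manifolds whose fundamental group has a nontrivial finitely presented normal subgroup $N$ of infinite index, and by the Scott--Shalen theorem finite generation of $N$ suffices. The analogue for a $\PD_3$-group $G$ is known when $N$ is of type $\FP_2$, by work of Thomas, Hillman and Bowditch~\cite{Tho84,Hil02,Bow04}. Hillman and Kochloukova~\cite{HK07} showed that finite generation suffices when $G/N$ is itself a Poincar\'e duality group. To our knowledge, the case of an arbitrary quotient, for instance an infinite torsion group, has remained open. Our first result settles it.

\begin{thm}[Theorems~\ref{thm:comm} and~\ref{thm:normal}]\label{thm:intro-normal}
Every finitely generated commensurated subgroup of a $\PD_3$-group is of type $\FP$. A $\PD_3$-group with a nontrivial finitely generated normal subgroup of infinite index is the fundamental group of a closed $3$-manifold.
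\end{thm}

The proof uses duality to turn the finiteness of the relations of a subgroup $H$ into a statement about cochains on the Cayley complex of $G$ that are closed away from $H$. When $H$ is commensurated, its cosets are parallel, and the periods of such a cochain can be computed by sliding cycles to infinity.

A general subgroup has no parallel copies, and we use $L^2$-Betti numbers instead. The following example shows what has to be excluded and where a bound should come from.

\begin{example}\label{ex:intro}
Let $B$ be the kernel of the map $F_2\times F_2\to\Z$ that sends the four standard generators to $1$. It is well known that $B$ is finitely generated but not of type $\FP_2$. It is also linear, left-orderable and of cohomological dimension two. So none of these properties forces a group to have finitely many relations. By Lemma~\ref{lem:gap} below, $b_2^{(2)}(B)$ must be infinite.

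Now let $H$ be the fundamental group of a compact orientable aspherical $3$-manifold $M$, and suppose that the fundamental group of each boundary component has infinite image in $H$. With $L^2$-coefficients we have $H^0(\partial M)=0$, and Lefschetz duality gives
\[
H_2(M)\cong H^1(M,\partial M)\hookrightarrow H^1(M).
\]
Thus $b_2^{(2)}(H)$ is bounded in terms of the number of generators of $H$. A subgroup of a $\PD_3$-group comes with no compact core $M$. Nevertheless the injection survives, with the boundary components replaced by the complementary components of a neighborhood of $H$ in the Cayley graph.
\end{example}

\begin{thm}[Theorems~\ref{thm:betti} and~\ref{thm:fp}]\label{thm:intro-fp}
Let $H$ be a subgroup of a $\PD_3$-group. Then
\[
b_2^{(2)}(H)\leq b_1^{(2)}(H).
\]
Suppose that $H$ is finitely generated and has a subgroup of finite index that is left-orderable, or residually a finite $p$-group, or satisfies the weak Atiyah conjecture. Then $H$ is of type $\FP$. In particular, this holds if $H$ is finitely generated and linear over a field.
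\end{thm}

The hypotheses concern $H$ alone, and the ambient $\PD_3$-group is arbitrary. The idea of deducing finite generation of a module from its von Neumann dimension and the Atiyah conjecture is due to Kropholler--Linnell--L\"uck~\cite{KLL09} and Jaikin-Zapirain--Linton~\cite{JL25}. The latter applied it to two-dimensional groups with vanishing second $L^2$-Betti number. No such vanishing is known for subgroups of $\PD_3$-groups, and the inequality above takes its place.

It follows that linear $\PD_3$-groups and left-orderable $\PD_3$-groups are almost coherent (Corollary~\ref{cor:classes}). There is also a converse.

\begin{thm}[see Theorem~\ref{thm:equiv} for the full list]\label{thm:intro-equiv}
A $\PD_3$-group is almost coherent if and only if its subgroups of infinite index are locally indicable, and if and only if its finitely generated subgroups of infinite index satisfy the strong Atiyah conjecture.
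\end{thm}

We fall short of a full analogue of the Scott--Shalen theorem in two respects. We do not prove that every $\PD_3$-group is almost coherent, and in Theorem~\ref{thm:intro-fp} we obtain type $\FP$ rather than a finite presentation.

Section~\ref{sec:review} collects the background. Section~\ref{sec:duality} expresses the homology of a subgroup through cochains with restricted support and derives a finiteness criterion. Section~\ref{sec:comm} verifies the criterion for commensurated subgroups, and Section~\ref{sec:l2} proves Theorem~\ref{thm:intro-fp}. These two sections are independent of each other. Section~\ref{sec:appl} contains the applications to normal subgroups and to almost coherence.

\subsubsection*{Notations}
Coefficient modules are left modules. If $H$ acts on a set of cells, a subset is \emph{$H$-finite} if it lies in finitely many $H$-orbits. The support of a cochain is the set of cells on which it is nonzero. A surface group is the fundamental group of a closed aspherical surface.

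\section{Review on Poincar\'e duality groups and \texorpdfstring{$L^2$}{L2}-Betti numbers}\label{sec:review}

\subsection{Subgroups and their relation modules}

We use the following properties of a $\PD_3$-group $G$. For the first two, see~\cite[Chapter VIII]{Bro82}.
\begin{enumerate}
\item[(P1)] If $G$ is orientable, there are isomorphisms $H^k(G;A)\cong H_{3-k}(G;A)$, natural in the $\Z G$-module $A$.
\item[(P2)] The group $G$ is torsion-free, and it has one end because $H^1(G;\Z G)=0$. Its subgroups of finite index are $\PD_3$-groups, and one of index at most two is orientable.
\item[(P3)] Subgroups of infinite index have cohomological dimension at most two (Strebel~\cite{Str77}).
\end{enumerate}

For a group $H$ with generators $h_1,\ldots,h_n$, the \emph{relation module} $P$ is defined by the exact sequence of right modules
\begin{equation}\label{eq:relation}
0\longrightarrow P\longrightarrow(\Z H)^n\xrightarrow{(h_1-1,\ldots,h_n-1)}\Z H\longrightarrow\Z\longrightarrow0.
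\end{equation}
The group $H$ is of type $\FP_2$ exactly when $P$ is finitely generated.

\begin{lemma}\label{lem:reduce}
Let $H$ be a finitely generated subgroup of a $\PD_3$-group $G$. If $H$ has infinite index, then $P$ is projective. If some subgroup of finite index in $H$ is of type $\FP_2$, then $H$ is of type $\FP$.
\end{lemma}

\begin{proof}
The first assertion follows from (P3). For the second, $H$ is of type $\FP_2$, since this property passes to overgroups of finite index. If $[G:H]=\infty$, then \eqref{eq:relation} is a resolution of the required kind. Otherwise (P2) applies.
\end{proof}

\subsection{Von Neumann dimension}\label{subsec:vn}

For a countable group $H$, let $\cU(H)\supset\C H$ be the algebra of operators affiliated with the group von Neumann algebra. We refer to~\cite[Chapters 6 and 8]{Luc02} for the following facts.

Every right $\cU(H)$-module has a dimension in $[0,\infty]$, with $\dim\cU(H)=1$. Dimension is additive in short exact sequences, and the dimension of a directed union of submodules is the supremum of their dimensions. The $L^2$-Betti numbers of $H$ are
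\begin{equation}\label{eq:betti}
b_k^{(2)}(H)=\dim H_k(H;\cU(H))=\dim H^k(H;\cU(H)),
\end{equation}
where the second equality is proved in~\cite[Section 2]{PT11}. Passing to a subgroup of finite index multiplies them by the index.

The \emph{rank} $\rk A$ of a matrix $A$ over $\Z H$ is the dimension of its image over $\cU(H)$. It does not change when $H$ is replaced by a larger group. A nonzero element $a\in\Z H$ has positive rank. If $a$ acts injectively on $\ell^2(H)$, then it is invertible in $\cU(H)$ and has rank one. This applies to $a=h-1$ when $h$ has infinite order.

\begin{defn}\label{def:gap}
The group $H$ satisfies the \emph{weak Atiyah conjecture} if there is an integer $l\geq1$ such that $\rk A\in\frac1l\Z$ for all matrices $A$ over $\Z H$. For torsion-free $H$, the \emph{strong Atiyah conjecture} is this statement with $l=1$. We say that $H$ has a \emph{rank gap} if there is $\delta>0$ such that $\rk a\geq\delta$ for all nonzero $a\in\Z H$.
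\end{defn}

The weak Atiyah conjecture implies a rank gap, and a rank gap passes to subgroups. We need three further results.
\begin{enumerate}
\item[(L1)] (Linnell~\cite{Lin92}) If $H$ is left-orderable, every nonzero element of $\C H$ acts injectively on $\ell^2(H)$. Thus $H$ has a rank gap with $\delta=1$.
\item[(L2)] (L\"uck~\cite{Luc94}) Let $H_1\supset H_2\supset\cdots$ be normal subgroups of finite index in $H$ with trivial intersection, and let $A$ be an $m\times m$ matrix over $\Z H$. If $r_j$ is the rank of the $\Q$-linear map that $A$ induces on $\Q[H/H_j]^m$, then $\rk A=\lim_j r_j/[H:H_j]$.
\item[(L3)] (Jaikin-Zapirain and L\'opez-\'Alvarez~\cite{JLA20}) Locally indicable groups satisfy the strong Atiyah conjecture.
\end{enumerate}
Here a group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.

\section{The homology of a subgroup via Poincar\'e duality}\label{sec:duality}

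In this section $G$ is an orientable $\PD_3$-group and $H$ is a subgroup.

\subsection{Cochains with \texorpdfstring{$H$}{H}-finite support}\label{subsec:cochains}

Take the Cayley graph of $G$ for a finite generating set, with $G$ acting on the left. Since $G$ is of type $\FP_2$, we can attach finitely many free $G$-orbits of $2$-cells along closed edge paths to obtain a complex $X$ with $H_1(X;\Z)=0$. The complex $X$ is connected and locally finite, and
\[
C_2(X)\longrightarrow C_1(X)\longrightarrow C_0(X)\longrightarrow\Z\longrightarrow0
\]
is the beginning of a free resolution, with finitely generated terms.

For a $\Z H$-module $V$, let $C_H^k(X;V)$ be the group of $H$-equivariant cochains $C_k(X)\to V$ with $H$-finite support. Set
\begin{align*}
H_H^1(X;V)&=\{z\in C^1_H(X;V): dz=0\}\big/\,dC_H^0(X;V),\\
H_H^2(X;V)&=\{c\in C^2_H(X;V): c\text{ vanishes on all finite $2$-cycles}\}\big/\,dC_H^1(X;V).
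\end{align*}
Without the condition on supports, the first formula computes $H^1(H;V)$.

\begin{lemma}\label{lem:dual}
For $k=1,2$ there are isomorphisms, natural in $V$,
\[
H_H^k(X;V)\cong H^k(G;\Ind_H^GV)\cong H_{3-k}(H;V).
\]
\end{lemma}

\begin{proof}
The induced module $\Ind_H^GV$ is the submodule of $\Hom_H(\Z G,V)$ consisting of the functions supported on finitely many cosets $Hg$. Each $C_k(X)$ is finitely generated and free. Hence the adjunction
\[
\Hom_G\bigl(C_k(X),\Hom_H(\Z G,V)\bigr)\cong\Hom_H(C_k(X),V)
\]
identifies $\Hom_G(C_k(X),\Ind_H^GV)$ with $C_H^k(X;V)$. For any extension of $C_*(X)$ to a resolution, the $2$-cocycles are the cochains that vanish on the kernel of $C_2(X)\to C_1(X)$. This gives the first isomorphism. The second is (P1) followed by Shapiro's lemma.
\end{proof}

\subsection{A finiteness criterion}

The next statement is the Bieri--Eckmann criterion~\cite{BE74} read through Lemma~\ref{lem:dual}. It is close in spirit to the coarse Alexander duality of~\cite{KK05}.

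\begin{prop}\label{prop:criterion}
Suppose that $H$ is finitely generated and has the following property.
\begin{itemize}
\item[$(\ast)$] For every $H$-finite set $K$ of $2$-cells there is an $H$-finite set $K'$ of edges such that, whenever $b$ is a finitely supported integral $1$-cochain with $\supp(db)\subset K$, there is a finitely supported integral $0$-cochain $f$ with $\supp(b-df)\subset K'$.
\end{itemize}
Then $H$ is of type $\FP$.
\end{prop}

\begin{proof}
Let $V=\prod_{i\in I}\Z H$ for a set $I$. We first show that $H_H^2(X;V)=0$.

For $c\in C_H^k(X;\Z H)$, let $\bar c(\sigma)$ be the coefficient of $1$ in $c(\sigma)$. The map $c\mapsto\bar c$ commutes with $d$. It is a bijection onto the finitely supported integral cochains, with inverse
\[
c(\sigma)=\sum_{h\in H}\bar c(h^{-1}\sigma)\,h,
\]
and $\supp c=H\cdot\supp\bar c$.

Let $c=(c_i)_{i\in I}$ represent a class in $H_H^2(X;V)$, put $K=\supp c$, and take $K'$ from $(\ast)$. Each $\bar c_i$ is finitely supported and vanishes on finite $2$-cycles. By Lemma~\ref{lem:dual} for the trivial subgroup, it represents an element of $H^2(G;\Z G)=0$. Hence $\bar c_i=d\bar b_i$ with $\bar b_i$ finitely supported. Since $\supp\bar c_i\subset K$, we may subtract a coboundary from $\bar b_i$ and assume that $\supp\bar b_i\subset K'$. Then $b=(b_i)_{i\in I}$ is supported in $HK'$, so it lies in $C_H^1(X;V)$, and $db=c$.

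By Lemma~\ref{lem:dual}, $H_1(H;V)=0$. Tensor \eqref{eq:relation} with $V$. The kernel of $V^n\to V$ is $\prod_IP$, so the vanishing of $H_1(H;V)$ says that
\[
P\otimes_{\Z H}\prod_I\Z H\longrightarrow\prod_IP
\]
is surjective. Take $I=P$, and write the element $(u)_{u\in P}$ as the image of a finite sum $\sum_ju_j\otimes v_j$. Then the $u_j$ generate $P$, and Lemma~\ref{lem:reduce} finishes the proof.
\end{proof}

\section{Commensurated subgroups}\label{sec:comm}

A subgroup $H\subset G$ is \emph{commensurated} if $H\cap gHg^{-1}$ has finite index in $H$ for every $g\in G$. Normal subgroups are commensurated.

\begin{thm}\label{thm:comm}
A finitely generated commensurated subgroup $H$ of a $\PD_3$-group $G$ is of type $\FP$.
\end{thm}

Before the proof we describe the geometry of the cosets of $H$. The method of moving paths to infinity through neighboring cosets comes from the study of semistability at infinity; see Conner--Mihalik~\cite{CM14}.

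By Lemma~\ref{lem:reduce}, we may intersect both groups with an orientable subgroup of finite index. We may also assume that $H$ is nontrivial, hence infinite, and that it has infinite index. These assumptions are in force for the rest of the section.

\subsection{The graph of cosets}

Construct $X$ from a generating set of $G$ that contains a generating set of $H$. The Cayley graph $Y$ of $H$ is then a subgraph of $X$. For a left coset $x=gH$ put $Y_x=gY$. This is an infinite, connected, locally finite graph with vertex set $x$. Distances in $X$ refer to the word metric $\operatorname{dist}$ of $G$. A cell or chain lies \emph{within distance $R$} of $x$ if all its vertices do.

Let $\Delta$ be the graph with vertex set $G/H$ in which two distinct cosets are adjacent when an edge of $X$ joins them. It is infinite and connected, and $G$ acts transitively on its vertices. The map $G\to G/H$ does not increase distances.

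\begin{lemma}\label{lem:cosets}
The graph $\Delta$ is locally finite. A subset of $G$ is $H$-finite if and only if it meets finitely many left cosets. There is $D\geq1$ such that, for adjacent $x,y\in\Delta$, every point of $x$ is within distance $D$ of $y$.
\end{lemma}

\begin{proof}
Since $H$ is commensurated, each double coset $HgH$ is a finite union of left cosets and also a finite union of right cosets. This gives the first two assertions.

For the third, by transitivity and local finiteness it suffices to treat one pair $x=H$, $y=gH$. Write $H$ as a finite union of cosets $(H\cap gHg^{-1})t_j$. For $u\in H\cap gHg^{-1}$ we have $ug\in gH$, and $\operatorname{dist}(ut_j,ug)=\operatorname{dist}(t_j,g)$ is bounded independently of $u$.
\end{proof}

\subsection{Sliding cycles between cosets}

In the rest of this section, chains are integral and may have infinite support. Since $X$ is locally finite, they have well-defined boundaries. They pair with finitely supported cochains, and $\langle b,\partial\tau\rangle=\langle db,\tau\rangle$.

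\begin{lemma}\label{lem:slide}
There is a constant $R$ with the following property. Let $x,y\in\Delta$ be adjacent, and let $\gamma$ be a $1$-cycle within distance $D$ of $x$. Then there are a $1$-cycle $\gamma'$ in $Y_y$ and a $2$-chain $\tau$ within distance $R$ of $x$ such that $\partial\tau=\gamma-\gamma'$.
\end{lemma}

\begin{proof}
Write $\gamma=\sum_en_ee$ as a sum of oriented edges. Each vertex $v$ of $\gamma$ is within distance $2D$ of $y$. Choose $\pi(v)\in y$ and a path $p_v$ of length at most $2D$ from $v$ to $\pi(v)$.

If an edge $e$ of $\gamma$ runs from $u$ to $v$, then $\pi(u)^{-1}\pi(v)$ is an element of $H$ whose length in $G$ is at most $4D+1$. There are finitely many such elements. So there is a path $q_e$ in $Y_y$ from $\pi(u)$ to $\pi(v)$ whose length is bounded independently of $x$, $y$, $\gamma$ and $e$.

The closed paths $e+p_v-q_e-p_u$ therefore have bounded length, and fall into finitely many $G$-orbits. As $H_1(X;\Z)=0$, we can write
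\[
e+p_v-q_e-p_u=\partial\tau_e,
\]
where $\tau_e$ is a finite $2$-chain within a uniform distance $R'$ of $u$. Put
\[
\gamma'=\sum_en_eq_e,\qquad\tau=\sum_en_e\tau_e,\qquad R=R'+D.
\]
Each cell occurs in only finitely many terms, so these sums are defined. The paths $p_v$ cancel in $\partial\tau$ because $\partial\gamma=0$. Hence $\partial\tau=\gamma-\gamma'$, and in particular $\gamma'$ is a cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
We verify property $(\ast)$ of Proposition~\ref{prop:criterion}. Let $K$ be an $H$-finite set of $2$-cells. By Lemma~\ref{lem:cosets}, there is a nonempty finite set $A\subset G/H$ such that no cell of $K$ is within distance $R$ of a coset outside $A$. The graph $\Delta\setminus A$ has finitely many components. After adding the finite ones to $A$, we may assume that all of them are infinite. Let $K'$ be the set of edges of $X$ with an endpoint in a coset belonging to $A$. It is $H$-finite by Lemma~\ref{lem:cosets}.

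Let $b$ be a finitely supported $1$-cochain with $\supp(db)\subset K$. We claim that
\begin{equation}\label{eq:periods}
\langle b,\gamma\rangle=0\quad\text{for every $1$-cycle $\gamma$ within distance $D$ of a coset $x\notin A$.}
\end{equation}
The component of $x$ in $\Delta\setminus A$ is infinite and locally finite, so it contains a simple ray $x=x_0,x_1,\ldots$. Starting from $\gamma_0=\gamma$, Lemma~\ref{lem:slide} gives cycles $\gamma_j$ in $Y_{x_j}$ for $j\geq1$, and chains $\tau_j$ within distance $R$ of $x_j$ with $\partial\tau_j=\gamma_j-\gamma_{j+1}$. No cell of $\tau_j$ belongs to $K$, so
\[
\langle b,\gamma_j\rangle-\langle b,\gamma_{j+1}\rangle=\langle db,\tau_j\rangle=0.
\]
The graphs $Y_{x_j}$ are pairwise disjoint, so for large $j$ they miss the finite support of $b$. This proves \eqref{eq:periods}.

For a vertex $v$ with $vH\notin A$, choose a simple ray $\rho_v$ in $Y_{vH}$ starting at $v$. As a chain it satisfies $\partial\rho_v=-v$. Define
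\[
f(v)=\begin{cases}-\langle b,\rho_v\rangle&\text{if }vH\notin A,\\ 0&\text{if }vH\in A.\end{cases}
\]
Two choices of $\rho_v$ differ by a cycle in $Y_{vH}$, so $f$ is independent of the choices by \eqref{eq:periods}.

The function $f$ is finitely supported. Indeed, it vanishes on every coset $x$ for which $Y_x$ misses $\supp b$. For each of the finitely many other cosets, deleting the edges of $\supp b$ cuts $Y_x$ into finitely many components. All but finitely many vertices of $x$ lie in an infinite component, and for these $\rho_v$ can be chosen to avoid $\supp b$.

Finally, let $e\notin K'$ be an edge from $u$ to $v$. The cosets $uH$ and $vH$ lie outside $A$ and are equal or adjacent. Thus $e+\rho_v-\rho_u$ is a cycle within distance $D$ of $uH$, and \eqref{eq:periods} gives
\[
0=\langle b,e+\rho_v-\rho_u\rangle=b(e)-f(v)+f(u).
\]
Hence $b-df$ is supported in $K'$.
\end{proof}

\section{The von Neumann dimension of the relation module}\label{sec:l2}

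\subsection{An inequality between \texorpdfstring{$L^2$}{L2}-Betti numbers}

We now carry out the argument indicated in Example~\ref{ex:intro}.

\begin{lemma}\label{lem:inject}
Let $H$ be a nontrivial subgroup of an orientable $\PD_3$-group $G$. Let $V$ be a $\Z H$-module in which no nontrivial element of $H$ fixes a nonzero vector. Then the map $H_H^1(X;V)\to H^1(H;V)$ that forgets supports is injective.
\end{lemma}

\begin{proof}
Suppose that $z\in C_H^1(X;V)$ equals $df$ for an $H$-equivariant function $f\colon G\to V$. We show that $f$ has $H$-finite support.

Let $S\subset G$ be a nonempty finite union of $H$-orbits that contains the endpoints of all edges in $\supp z$. Since $H$ is infinite, so is $S$. Remove the vertices of $S$ from the Cayley graph. The function $f$ is constant on each component $C$ of the remaining graph. Every component is joined to $S$ by an edge, and the edges meeting $S$ form finitely many $H$-orbits. Hence the components form finitely many $H$-orbits.

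If a nontrivial element of $H$ stabilizes $C$, then it fixes the value of $f$ on $C$, and this value is zero.

Suppose instead that $C$ has trivial stabilizer. If two edges $e$ and $he$ both join $C$ to $S$, then $hC=C$, and so $h=1$. Thus only finitely many edges join $C$ to its complement. The complement contains the infinite set $S$, and $G$ has one end, so $C$ is finite.

It follows that $f$ is supported on $S$ together with finitely many orbits of finite components.
\end{proof}

\begin{thm}\label{thm:betti}
Every subgroup $H$ of a $\PD_3$-group $G$ satisfies $b_2^{(2)}(H)\leq b_1^{(2)}(H)$. If $H$ is nontrivial, has infinite index and is generated by $n$ elements, then its relation module $P$ satisfies
\begin{equation}\label{eq:dimP}
\dim\bigl(P\otimes_{\Z H}\cU(H)\bigr)\leq n-1.
\end{equation}
\end{thm}

\begin{proof}
For the first assertion we may assume that $H$ is nontrivial and, by multiplicativity, that $G$ is orientable. Since $H$ is torsion-free, $h-1$ is invertible in $\cU(H)$ for all $h\neq1$. Lemmas~\ref{lem:dual} and~\ref{lem:inject} give
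\[
H_2(H;\cU(H))\cong H_H^1(X;\cU(H))\hookrightarrow H^1(H;\cU(H)).
\]
By naturality these maps are right $\cU(H)$-linear. The inequality follows from \eqref{eq:betti}.

For the second assertion, \eqref{eq:relation} is a projective resolution by Lemma~\ref{lem:reduce}. Thus the complex
\[
0\longrightarrow P\otimes_{\Z H}\cU(H)\longrightarrow\cU(H)^n\longrightarrow\cU(H)\longrightarrow0
\]
computes $H_*(H;\cU(H))$. The map $\cU(H)^n\to\cU(H)$ is onto, so its kernel has dimension $n-1$. In particular $b_1^{(2)}(H)$ is finite, and additivity gives
\[
\dim\bigl(P\otimes_{\Z H}\cU(H)\bigr)=b_2^{(2)}(H)+n-1-b_1^{(2)}(H)\leq n-1.\qedhere
\]
\end{proof}

\subsection{Projective modules of finite dimension}

It remains to pass from \eqref{eq:dimP} to finite generation. We do this in two ways, both based on the following observation.

\begin{lemma}\label{lem:functionals}
Let $P$ be a projective $\Z H$-module and $P_0\subset P$ a finitely generated submodule. If every homomorphism $P\to\Z H$ that vanishes on $P_0$ is zero, then $P$ is finitely generated.
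\end{lemma}

\begin{proof}
Realize $P$ as a direct summand of a free module $F$. All but finitely many coordinate functions of $F$ vanish on $P_0$, and hence on $P$. So $P$ lies in a finitely generated free summand $F_0\subset F$, and the projection $F\to P$ maps $F_0$ onto $P$.
\end{proof}

The next lemma follows the method of~\cite{KLL09,JL25}. Only the ranks of single elements enter the proof.

\begin{lemma}\label{lem:gap}
Suppose that $H$ has a rank gap. Then every projective right $\Z H$-module $P$ with $\dim(P\otimes_{\Z H}\cU(H))<\infty$ is finitely generated.
\end{lemma}

\begin{proof}
Let $\delta$ be as in Definition~\ref{def:gap}. The module $P\otimes\cU(H)$ is the directed union of the images of $P_0\otimes\cU(H)$, where $P_0$ runs over the finitely generated submodules of $P$. Since its dimension is finite, there is such a $P_0$ with
\[
\dim\bigl((P/P_0)\otimes_{\Z H}\cU(H)\bigr)<\delta.
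\]
Let $\varphi\colon P\to\Z H$ vanish on $P_0$. The right ideal $\varphi(P)\,\cU(H)$ is a quotient of $(P/P_0)\otimes\cU(H)$. Hence every $a\in\varph i(P)$ has rank less than $\delta$, and is therefore zero. Now apply Lemma~\ref{lem:functionals}.
\end{proof}

\begin{lemma}\label{lem:resp}
Suppose that $H$ is finitely generated and residually a finite $p$-group. Then every projective right $\Z H$-module $P$ with $\dim(P\otimes_{\Z H}\cU(H))<\infty$ is finitely generated.
\end{lemma}

\begin{proof}
Let $\fm$ be the kernel of the augmentation $\Z H\to\F_p$. We first bound the dimension of the $\F_p$-vector space $P/P\fm$.

Let $u_1,\ldots,u_m\in P$ be linearly independent modulo $P\fm$. Choose homomorphisms $P\to\F_p$ dual to them, and lift these by projectivity to $\varphi_1,\ldots,\varphi_m\colon P\to\Z H$. The matrix $A=(\varphi_i(u_j))$ is congruent to the identity modulo $\fm$. If $Q$ is a finite $p$-group quotient of $H$, then $\F_p[Q]$ is a local ring with residue field $\F_p$, so $A$ is invertible over $\F_p[Q]$. The endomorphism of $\Z[Q]^m$ given by $A$ thus has determinant prime to $p$, and has full rank over $\Q$. By (L2), $\rk A=m$. Since $A$ factors through $P$, we obtain $m\leq\dim(P\otimes\cU(H))$.

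Consequently $P=P_0+P\fm$ for a finitely generated submodule $P_0$. If $\varphi\colon P\to\Z H$ vanishes on $P_0$, then $\varphi(P)=\varphi(P)\fm$, and so $\varphi(P)\subset\bigcap_k\fm^k$. The image of $\fm$ in each ring $(\Z/p^j)[Q]$ is nilpotent, and these rings separate the elements of $\Z H$. Hence $\varphi=0$, and Lemma~\ref{lem:functionals} applies.
\end{proof}

\begin{thm}\label{thm:fp}
Let $H$ be a finitely generated subgroup of a $\PD_3$-group $G$. Then $H$ is of type $\FP$ if it has a subgroup of finite index with one of the following properties:
\begin{enumerate}
\item it has a rank gap, as is the case if it is left-orderable or satisfies the weak Atiyah conjecture;
\item it is residually a finite $p$-group for some prime $p$;
\item it is linear over a field.
\end{enumerate}
\end{thm}

\begin{proof}
A finitely generated linear group is virtually residually a finite $p$-group for some $p$, by a theorem of Platonov; see~\cite[Chapter 4]{Weh73}. So (3) reduces to (2). By Lemma~\ref{lem:reduce}, we may assume that $H$ itself has property (1) or (2), and that it is nontrivial and of infinite index. Its relation module $P$ is projective and satisfies \eqref{eq:dimP}. By Lemma~\ref{lem:gap} or Lemma~\ref{lem:resp}, $P$ is finitely generated.
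\end{proof}

\section{Application to normal subgroups and almost coherence}\label{sec:appl}

\subsection{Finitely generated normal subgroups}

We combine Theorem~\ref{thm:comm} with two known results about a $\PD_3$-group $G$.
\begin{enumerate}
\item[(N1)] If $N$ is a nontrivial normal subgroup of infinite index and of type $\FP_2$, then either $N\cong\Z$, or $N$ is a surface group and $G/N$ has two ends. See~\cite[Chapter 2]{Hil02}, together with~\cite{Eck87}.
\item[(N2)] If $G$ has an infinite cyclic normal subgroup, then it is the fundamental group of a closed Seifert fibered $3$-manifold (Bowditch~\cite{Bow04}).
\end{enumerate}

\begin{thm}\label{thm:normal}
Let $G$ be a $\PD_3$-group with a nontrivial finitely generated normal subgroup $N$ of infinite index. Then one of the following holds.
\begin{enumerate}
\item $N\cong\Z$, and $G$ is the fundamental group of a closed Seifert fibered $3$-manifold.
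\item $N$ is a surface group, and $G$ is the fundamental group of a surface bundle over the circle or of a union of two twisted interval bundles over closed surfaces.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:comm}, $N$ is of type $\FP$, so (N1) applies. If $N\cong\Z$, we conclude by (N2).

The other case is standard. The two-ended group $G/N$ has a finite normal subgroup with quotient $\Z$ or $\Z/2*\Z/2$. Let $N'\subset G$ be the preimage of this finite subgroup. A torsion-free group containing a surface group with finite index is a Poincar\'e duality group of dimension two, and hence a surface group~\cite{Eck87}. So $N'=\pi_1(\Sigma)$ for a closed aspherical surface $\Sigma$.

If $G/N'\cong\Z$, the monodromy is induced by a homeomorphism of $\Sigma$ by the Dehn--Nielsen theorem, and $G$ is the fundamental group of its mapping torus. Otherwise $G=G_1*_{N'}G_2$ with $[G_i:N']=2$. Each $G_i$ is then a surface group $\pi_1(\Sigma_i)$, and the inclusion $N'\subset G_i$ is induced by a double cover $\Sigma\to\Sigma_i$. The mapping cylinders of these covers are twisted interval bundles, and their union along $\Sigma$ has fundamental group $G$.
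\end{proof}

\subsection{Almost coherence and local indicability}

The following lemma can also be extracted from~\cite{KK05}. We deduce it from Theorem~\ref{thm:betti}.

\begin{lemma}\label{lem:indicable}
Let $H$ be a nontrivial subgroup of infinite index in a $\PD_3$-group. If $H$ is of type $\FP_2$, then it maps onto $\Z$.
\end{lemma}

\begin{proof}
Choose $n$ generators of $H$. The relation module $P$ is the image of an idempotent matrix over $\Z H$, whose trace we denote by $t\in\Z H$. The coefficient of $1$ in $t$ equals $\dim(P\otimes\cU(H))$. The sum of all coefficients of $t$ equals the rank of the abelian group $P\otimes_{\Z H}\Z$.

Eckmann~\cite{Eck86} proved that, for a group of rational cohomological dimension at most two, the coefficients of the trace of an idempotent matrix sum to zero over each conjugacy class of elements of infinite order. Since $H$ is torsion-free, the two numbers above agree. By \eqref{eq:dimP}, $P\otimes_{\Z H}\Z$ has rank at most $n-1$. Hence $H_1(H;\Z)$, which is the cokernel of $P\otimes_{\Z H}\Z\to\Z^n$, has positive rank.
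\end{proof}

\begin{thm}\label{thm:equiv}
For a $\PD_3$-group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is almost coherent.
\item Every subgroup of infinite index is locally indicable.
\item Every subgroup of infinite index is left-orderable.
\item Every finitely generated subgroup of infinite index satisfies the strong Atiyah conjecture.
\item Every finitely generated subgroup of infinite index has a rank gap.
\end{enumerate}
\end{thm}

\begin{proof}
Lemma~\ref{lem:indicable} shows that (1) implies (2). Condition (2) implies (3) by the theorem of Burns--Hale~\cite{BH72}, and it implies (4) by (L3). Condition (3) implies (5) by (L1), and (4) implies (5) by definition. Finally, (5) implies (1) by Theorem~\ref{thm:fp} and (P2).
\end{proof}

\begin{cor}\label{cor:classes}
Let $G$ be a $\PD_3$-group with a subgroup of finite index that is linear, left-orderable, residually a finite $p$-group, or satisfies the weak Atiyah conjecture. Then the following hold.
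\begin{enumerate}
\item $G$ is almost coherent, and its subgroups of infinite index are locally indicable.
\item If $G$ has infinite abelianization, then $G$ is locally indicable.
\item Every finitely generated subgroup of infinite index is free or contains a surface group.
\end{enumerate}
\end{cor}

\begin{proof}
Each of the four properties passes to subgroups, so (1) follows from Theorems~\ref{thm:fp} and~\ref{thm:equiv}. A nonzero homomorphism $G\to\Z$ is nonzero on every subgroup of finite index, and together with (1) this gives (2).

For (3), suppose that the subgroup is not free. By the theorems of Grushko and Stallings, it has a finitely generated one-ended free factor. This factor has cohomological dimension two and is of type $\FP_2$ by (1). Kapovich and Kleiner~\cite{KK05} proved that every one-ended two-dimensional subgroup of type $\FP_2$ in a $\PD_3$-group contains a surface group.
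\end{proof}

\begin{remark}
These results restrict a possible counterexample to almost coherence. Suppose that a finitely generated subgroup $H$ of a $\PD_3$-group is not of type $\FP_2$. Then $H$ is not commensurated, not virtually left-orderable, and not virtually residually a finite $p$-group for any $p$. Moreover, $\Z H$ contains nonzero elements of arbitrarily small rank. We do not know how to exclude such subgroups.
\end{remark}

\end{document}
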